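\documentclass[12pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\inlinesubsection}[1]{\medskip\noindent\refstepcounter{subsection}\textbf{\thesubsection\ #1. }}
\DeclareMathOperator{\riem}{Rm}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\scal}{Scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\textbf{Curvature bounds beyond $L^1$ for closed Ricci flows}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
On any closed Ricci flow, up to a finite singular time, every eigenvalue of the curvature operator other than the largest is bounded in $L^p$ for all $p<3/2$, and $\nabla\riem$ is bounded in $L^q$ for all $q<1$. Neither threshold can be raised, and no type--I assumption is made. We also show that the $L^1$ norm of the curvature converges at the singular time. The proof decomposes cylindrical regions into slabs, whose $(n-3)$--content is controlled by polynomial approximation.
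\end{abstract}

\section{Introduction}

Let $(M,g(t))_{t\in[0,T)}$, $T<+\infty$, be a solution of the Ricci flow
$$\partial_t g=-2\ric$$
on a closed connected manifold of dimension $n\geq3$. If $T$ is a singular time, the curvature is unbounded, and one asks which of its integral norms stay finite.

The shrinking product $\mathbb S^2\times T^{n-2}$ shows that nothing better than $L^1$ can hold for the full curvature tensor. Bounds in $L^p$, $p<1$, are due to Gianniotis \cite{G1} for type--I flows, and to Bamler \cite{B2} and Fang--Li \cite{FL1} in general. For type--I flows the $L^1$ bound was proved by Gianniotis \cite{G2} when $n=3$ and by Gianniotis--Leskas \cite{GL} for all $n$. The type--I assumption was then removed by Fang--Li \cite{FL2} for $n\leq4$, and recently by Li \cite{Li} in every dimension.

In the product example a single eigenvalue of the curvature operator blows up. We show that this eigenvalue is the only obstruction to higher integrability. Let $\lambda_1\geq\lambda_2\geq\cdots$ be the eigenvalues of the curvature operator, and let $\Lambda$ be a constant for which Perelman's entropy satisfies
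\begin{equation}\label{entropy}
\nu(g(0),2T)\geq-\Lambda .
\end{equation}
Put $V=\sup_t\vol_{g(t)}(M)$. This number is bounded in terms of $n,\Lambda,T$ and $\vol_{g(0)}(M)$.

\begin{theorem}\label{main}
Let $(M,g(t))_{t\in[0,T)}$ be a closed Ricci flow satisfying \eqref{entropy}, and let $1<p<\frac32$ and $\frac23<q<1$. Then for every $t\in(0,T)$
\begin{align}
\int_M|\riem|\,dV_{g(t)}&\leq C(n,\Lambda)\,Vt^{-1},\label{L1}\\
\int_M\sum_{i\geq2}|\lambda_i|^p\,dV_{g(t)}&\leq C(n,\Lambda,p)\,Vt^{-p},\label{Lp}\\
\int_M|\nabla\riem|^q\,dV_{g(t)}&\leq C(n,\Lambda,q)\,Vt^{-3q/2}.\label{Lq}
\end{align}
In every dimension $n\geq3$ there are type--I flows for which \eqref{Lp} fails for all $p>\frac32$, and type--I flows for which \eqref{Lq} fails for $q=1$.
\end{theorem}

Estimate \eqref{L1} is the bound of \cite{GL,Li}, which we obtain by a different argument. The new estimates are \eqref{Lp} and \eqref{Lq}; the results of \cite{GL,FL2,Li} give only $p=1$ and $q=\frac23$. By \eqref{Lp}, the negative parts of the sectional and Ricci curvatures are bounded in $L^p$ for every $p<\frac32$. We do not decide whether \eqref{Lp} holds at $p=\frac32$.

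Our second result replaces the $L^1$ bound by a limit. Let $\Omega\subset M$ be the open set of points having a neighbourhood on which the curvature stays bounded, and let $g(T)$ be the limit metric on $\Omega$. Let $\riem_{\rm cyl}$ be the curvature tensor of the round $\mathbb S^2\times\mathbb R^{n-2}$ of scalar curvature $1$.

\begin{theorem}\label{limit}
For every closed Ricci flow $(M,g(t))_{t\in[0,T)}$ there is $\Theta\in[0,\infty)$ such that
$$\lim_{t\to T}\int_MF(\riem)\,dV_{g(t)}=\int_\Omega F(\riem)\,dV_{g(T)}+\Theta\,F(\riem_{\rm cyl})$$
for every Lipschitz, $O(n)$--invariant function $F$ that is positively homogeneous of degree one. In particular $\int_M|\riem|\,dV_{g(t)}$ converges, and $\vol_{g(t)}(M)$ extends to a $C^1$ function on $[0,T]$.
\end{theorem}

The volume was previously known to be Lipschitz \cite[Corollary 1.3]{Li}.

Both theorems come from one weighted estimate. Define the curvature radius by
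$$r(x,t)=\sup\big\{\rho\leq\sqrt t:\ |\riem|\leq\rho^{-2}\text{ on }B_{g(t)}(x,\rho)\times([t-\rho^2,t+\rho^2]\cap[0,T))\big\}.$$
Let $\mathcal C$ be the closed cone of nonnegative multiples of rotations of $\riem_{\rm cyl}$. The \emph{cylindrical defect} is
$$\mathcal D=\dist(\riem,\mathcal C)+r\,|\nabla\riem|+(r^{-2}-K\scal)_+ ,$$
where $K=K(n)$ is fixed in Lemma \ref{terminal}.

\begin{theorem}\label{weighted}
Under the assumption \eqref{entropy}, for every $a\in(0,1)$ and $t\in(0,T)$,
$$\int_M\mathcal D\,r^{-a}\,dV_{g(t)}\leq C(n,\Lambda,a)\,Vt^{-1-a/2}.$$
The estimate is false for $a=1$.
\end{theorem}

Quantitative stratification does not give this. A point may look cylindrical over a long range of scales and still lie in a cap modelled on the Bryant soliton, and such points have to be confined to a set of codimension one in the axis $\mathbb R^{n-2}$. We describe cylindrical regions by \emph{slabs}, in which the sphere has size $\sigma$ and the metric varies along the axis only on the much larger scale $L\sigma$. While the sphere shrinks by a factor $\theta$, the relative variation of its area grows by $\theta^{-2}$, and the $k$--th derivatives along the axis grow no faster (Lemma \ref{evolution}). So on pieces of relative size $\theta^{2/k}$ the area is close to a polynomial, and further subdivision is needed only near a few of its level sets. The $(n-3)$--content of the slabs whose extinction time is close to a given time therefore grows by at most $C\theta^{-2/k}\log\theta^{-1}$ (Lemma \ref{decomposition}). Since $k$ is arbitrary, this loss is smaller than any prescribed power.

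Trading a growth factor for its $k$--th root by polynomial approximation is Yomdin's idea \cite{Y}. The induction on the entropy comes from Cheeger--Naber \cite{CN} and Jiang--Naber \cite{JN}, and is used for the Ricci flow in \cite{GL}. The reduction to $\mathbb S^2\times\mathbb R^{n-2}$ within one time slice rests on Bamler's theory \cite{B1,B2} and also appears in \cite{Li}. The spectral analysis on the cylinder is standard, see Brendle \cite{Br}. High order information at singular points plays a related role in Figalli--Ros-Oton--Serra \cite{FRS} and Bamler--Lai \cite{BL}. We use neither a neck structure theorem nor a \L ojasiewicz inequality.

\section{Preliminaries}

Throughout the paper $m=n-2$.

\inlinesubsection{A priori bounds} The maximum principle gives $\scal\geq-n/(2t)$. By \eqref{entropy} and Perelman's monotonicity \cite{P}, all pointed Nash entropies of the flow are at least $-\Lambda$, and $\mu(g(t),T)\geq-\Lambda$. Testing the latter with a constant function shows that $v=\log((4\pi T)^{-n/2}\vol_{g(t)}M)-n+\Lambda$ satisfies $v'\leq v/T$. This is the bound on $V$ mentioned above.

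Inclusion of parabolic neighbourhoods shows that $r$ is Lipschitz in space and $r^2$ is Lipschitz in time. Together with Shi's estimates we have
\begin{equation}\label{radius}
|\nabla r|\leq1,\qquad|\partial_tr^2|\leq C(n),\qquad|\riem|\leq r^{-2},\qquad\mathcal D\leq C(n)r^{-2}.
\end{equation}

\inlinesubsection{Conjugate heat kernels} To prove Theorem \ref{weighted} we rescale and translate so that the flow starts at time $-1$ and the time under consideration is $0$. We may also pass to the orientable double cover. This does not change $r$ or $\mathcal D$, and it does not decrease the Nash entropy, since the heat kernel of the cover is pointwise smaller. We call the resulting flow \emph{normalized}. It satisfies $\scal\geq-n$ on $[-\frac12,0]$.

Let $\nu_{x;t}$ be the conjugate heat kernel measure and $\mathcal N_x(\tau)\leq0$ the Nash entropy based at $(x,0)$. For smooth $u$,
\begin{equation}\label{transport}
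\frac d{dt}\int_Mu\,d\nu_{x;t}=\int_M(\partial_t-\Delta)u\,d\nu_{x;t}.
\end{equation}
Let $d_\sigma(x,x')$ be the $W_1$--distance between $\nu_{x;-\sigma^2}$ and $\nu_{x';-\sigma^2}$ with respect to $g(-\sigma^2)$, and put $B^*(x,\sigma)=\{x'\in M:d_\sigma(x,x')<\sigma\}$. Both $d_\sigma$ and $\mathcal N_x(\sigma^2)$ are nonincreasing in $\sigma$. The following facts are in \cite[Propositions 3.12, 5.13, Corollary 5.11, Theorems 6.2, 9.8, 9.11, 10.2]{B1}.

\begin{lemma}\label{bamler}
On a normalized flow let $x\in M$ and $0<\sigma\leq\frac14$. There are $H(n),\epsilon_n>0$ such that:
\begin{enumerate}
\item There is a point $z$, called a centre of $x$ at time $-\sigma^2$, with $\int d_{g(-\sigma^2)}^2(z,\cdot)\,d\nu_{x;-\sigma^2}\leq H\sigma^2$. At that time the ball of radius $\sqrt{2H}\sigma$ about $z$ has volume at least $c(n,\Lambda)\sigma^n$.
\item $\int\scal\,d\nu_{x;-\sigma^2}\leq n/(2\sigma^2)$.
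\item $\vol_{g(0)}B^*(x,\sigma)\leq C(n)\sigma^n$. For $\lambda\leq1$, the set $\{d_\sigma(x,\cdot)<A\sigma\}$ is covered by $C(n,A)\lambda^{-n-2}$ balls $B^*(\cdot,\lambda\sigma)$.
\item $|\mathcal N_x(\sigma^2)-\mathcal N_{x'}(\sigma^2)|\leq C(n)\sigma^{-1}d_\sigma(x,x')$. If $\mathcal N_x(\sigma^2)\geq-\epsilon_n$, then $r(x,0)\geq\epsilon_n\sigma$.
\end{enumerate}
\end{lemma}

We use Bamler's almost splitting theorem in the following form.

\begin{lemma}\label{splitting}
For $C_1\geq C(n,\Lambda)$ and $\lambda\in(0,1)$ the following holds. Let $\xi_j\to0$, and let $(M_j,g_j(t))_{t\in[-\xi_j^{-1},0]}$ be closed Ricci flows with Nash entropies at least $-\Lambda$. Suppose that $M_j$ contains at least $C_1\lambda^{1-m}$ points, any two of which satisfy
$$\mathcal N_x(\xi_j)-\mathcal N_x(\xi_j^{-1})\leq\xi_j,\qquad d_1(x,x')\leq2,\qquad d_\lambda(x,x')\geq\lambda .$$
Let $x_j$ be one of them. Along a subsequence, the flows and the measures $\nu_{x_j;t}$ converge locally smoothly for $t<0$ to the standard shrinker $\mathbb R^n$, $\mathbb S^2\times\mathbb R^m$ or $\mathbb{RP}^2\times\mathbb R^m$ with its Gaussian measure. In the first case $\mathcal N_{x_j}(\tau)\to0$ for every $\tau$.
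\end{lemma}

\begin{proof}
By \cite[Proposition 7.1]{B2} the points are $(\epsilon_j,1)$--selfsimilar, and by \cite[Proposition 10.8]{B2} (see also \cite[Theorem 9.1]{KS}) $x_j$ is weakly $(m,\epsilon_j,1)$--split, where $\epsilon_j\to0$. By \cite[Sections 12 and 15]{B2}, a subsequential $\mathbb F$--limit is a metric soliton that splits off $\mathbb R^m$. Its singular set is invariant under translations and under the selfsimilar flow, but has parabolic dimension at most $n-2$, so it is empty. Hence the limit is complete, the convergence is smooth, and the Nash entropies converge \cite[Theorems 2.3--2.5, 2.10]{B2}. The classification of shrinking surfaces finishes the proof.
\end{proof}

\inlinesubsection{Pseudolocality and algebraic sets} We use pseudolocality in the form of \cite[Theorem 10.3]{P} and \cite{Lu}. If, on a closed Ricci flow, $|\riem|_{g(t)}\leq\rho^{-2}$ on $B_{g(t)}(x,\rho)$ and this ball has volume at least $v\rho^n$, then $|\riem|\leq(\epsilon\rho)^{-2}$ on $B_{g(t)}(x,\epsilon\rho)\times[t,t+\epsilon^2\rho^2]$ as long as the flow exists. Here $\epsilon=\epsilon(n,v)>0$.

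We also use Wongkew's theorem \cite{W}. If $P\not\equiv0$ is a polynomial of degree at most $k$ on $\mathbb R^m$ and $s\leq\rho$, then every ball $B$ of radius $\rho$ satisfies
\begin{equation}\label{wongkew}
\vol\{y\in B:\dist(y,\{P=0\})\leq s\}\leq C(m,k)\,s\rho^{m-1}.
\end{equation}

\section{Splitting and regularity on slabs}

Fix $a\in(0,1)$, put $\gamma=(1+a)/2$, and fix an integer $k\geq2$ with $2/k<\gamma-a$. We will choose a small $\theta$, then a small $\delta$, then a large $L_0$, all depending only on $n$ and $a$. Until the end of Lemma \ref{decomposition}, constants $C$ depend only on $n$ and $a$, while constants $C_\theta$ may also depend on $\theta$.

\inlinesubsection{Cylinders and slabs} Let $Z=\mathbb S^2\times\mathbb R^m$, with points $(\omega,y)$, and let $Z_\rho=\mathbb S^2\times B_\rho$, where $B_\rho=\{|y|<\rho\}$. Put
$$\bar g(t)=-2t\,g_{\mathbb S^2}+dy^2,\qquad\bar g=\bar g(-1).$$
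We write $\|\cdot\|$ for the $C^{10,1/2}$ norm defined by $\bar g$, and $\partial^j$ for any partial derivative of order $j$ in $y$. A tensor $h$ on $Z$ is regarded as a family of sections $h(\cdot,y)$ of a fixed bundle over $\mathbb S^2$.

For $\zeta=(\beta,v,G)\in\mathbb R\times\mathbb R^3\times\mathrm{Sym}_m$ let
$$g_\zeta(t)=2(\beta-t)\,\psi_v^*g_{\mathbb S^2}+(I+G)_{ij}\,dy^idy^j,\qquad h_\zeta(t)=g_\zeta(t)-\bar g(t),\qquad h_\zeta=h_\zeta(-1).$$
Here $\psi_v$ is the time one map of the conformal field $\nabla\langle v,\omega\rangle$. Every M\"obius pullback of $g_{\mathbb S^2}$ has the form $\psi_v^*g_{\mathbb S^2}$. We restrict $\zeta$ to a small closed ball on which $\zeta\mapsto h_\zeta$ is an embedding. Its tangent space at $0$ is
$$\mathcal T=\mathrm{span}\{g_{\mathbb S^2},\ \omega^\alpha g_{\mathbb S^2},\ dy^idy^j\}.$$
Set $e(h,y)=\min_\zeta\|h(\cdot,y)-h_\zeta\|_{\mathbb S^2}$.

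\begin{definition}
A slab in a normalized flow is a tuple $Q=(\Phi,t,\sigma,L)$ with $L\geq1$, $\sigma>0$ and $-\frac1{16}\leq t\leq-\frac12\sigma^2$, where $\Phi:Z_{10L}\to M$ is an embedding such that $h=\sigma^{-2}\Phi^*g(t)-\bar g$ satisfies
\begin{itemize}
\item[s1)] $L^j\|\partial^jh\|_{Z_{10L}}\leq\delta$ for $0\leq j\leq k$,
\item[s2)] $e(h,y)\leq L^{-\gamma}$ for $y\in B_{10L}$.
\end{itemize}
Its extinction time, its weight, and the set of points it carries are
$$T_Q=t+\sigma^2,\qquad W(Q)=\sigma^{m-a}L^{m-\gamma},\qquad A(Q)=\{x\in M:\nu_{x;t}(\Phi(Z_L))\geq\tfrac12\}.$$
\end{definition}

\begin{lemma}\label{carry}
If $A(Q)\neq\emptyset$, then $|t|,|T_Q|\leq4n\sigma^2$. If moreover $L\leq L_0$, then $A(Q)$ is covered by $C(n,L_0)$ balls $B^*(\cdot,\sigma/2)$.
\end{lemma}

\begin{proof}
At time $t$ we have $\scal\geq1/(2\sigma^2)$ on the image of $\Phi$. Lemma \ref{bamler}(2) gives $\frac1{4\sigma^2}\leq n+\frac n{2|t|}\leq\frac n{|t|}$, which proves the first claim. A centre at time $t$ of a point of $A(Q)$ lies within $\sqrt{4H|t|}$ of $\Phi(Z_L)$. So $A(Q)$ has $d_{\sqrt{|t|}}$--diameter at most $CL\sigma$, and Lemma \ref{bamler}(3) applies.
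\end{proof}

\inlinesubsection{Entropy pinching} For $\sigma\leq\xi\leq\frac14$ define
$$\mathcal P_{\sigma,\xi}(x)=\{x'\in B^*(x,\sigma):\mathcal N_{x'}(\xi\sigma^2)-\mathcal N_{x'}(\xi^{-1}\sigma^2)\leq\xi\}.$$

\begin{lemma}[trichotomy]\label{trichotomy}
There is $C_1=C_1(n,\Lambda)$ such that, for $\lambda\in(0,1)$ and $\sigma\leq\xi\leq\xi(n,\Lambda,a,\delta,\lambda)$, each set $\mathcal P=\mathcal P_{\sigma,\xi}(x)$ in a normalized flow satisfies one of the following.
\begin{enumerate}
\item $\mathcal P$ is covered by at most $C_1\lambda^{1-m}$ balls $B^*(\cdot,\lambda\sigma)$.
\item $r(\cdot,0)\geq\sigma$ on $\mathcal P$.
\item $\mathcal P\subset A(Q)$ for a slab $Q=(\Phi,-\lambda^2\sigma^2,\lambda\sigma,C_1/\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take counterexamples with $\xi_j\to0$, rescaled so that $\sigma=1$. Since (1) fails, a maximal subset of $\mathcal P$ with mutual distances $d_\lambda\geq\lambda$ satisfies the hypotheses of Lemma \ref{splitting}. By orientability the limit is $\mathbb R^n$ or $(Z,\bar g(t))$. Every $x\in\mathcal P$ has $d_1(x,x_j)\leq2$.

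In the first case Lemma \ref{bamler}(4) gives $\mathcal N_x(\rho^2)\geq-o(1)-C/\rho$ for each fixed $\rho\geq1$. With $\rho=\rho(n)$ large, the same lemma gives (2) for large $j$.

In the second case we identify large subsets of $Z$ with their images in $M_j$. The centres at time $-1$ of all $x\in\mathcal P$ lie in $Z_{C(n)}$, so $\nu_{x;-1}(Z_{C_1/2})\geq\frac34$ if $C_1$ is large. Apply \eqref{transport} to a cutoff function of $y$ that equals $1$ on $B_{C_1/2}$ and is supported in $B_{C_1}$. This gives
$$\nu_{x;-\lambda^2}(Z_{C_1})\geq\tfrac34-C(n)C_1^{-2}-o(1)\geq\tfrac12 .$$
Let $\Phi$ be the chart at time $-\lambda^2$ composed with $y\mapsto\lambda y$. Then $h\to0$ smoothly on $Z_{10C_1/\lambda}$, so (3) holds for large $j$.
\end{proof}

\inlinesubsection{Regularity along the axis} Let $D_\theta(\omega,y)=(\omega,\theta y)$ and $\mathcal Rh=\theta^{-2}D_\theta^*h$. Then
\begin{equation}\label{rescale}
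\mathcal R\bar g(-\theta^2)=\bar g,\qquad\mathcal Rh_{(\beta,v,G)}(-\theta^2)=h_{(\theta^{-2}\beta,v,G)} .
\end{equation}
The Lichnerowicz Laplacian of $\bar g(t)$ is $\Delta_y+\frac1{2|t|}\mathcal A$, where $\mathcal A$ is the Lichnerowicz Laplacian of the unit sphere acting on $h(\cdot,y)$. The solution operator of its heat equation from time $-1$ to time $-\theta^2$ is therefore $e^{(1-\theta^2)\Delta_y}\theta^{-\mathcal A}$. The four types of components behave as follows.
\begin{center}
\begin{tabular}{lcc}
component&eigenvalues of $-\mathcal A$&factor from $\mathcal R$\\ \hline
$dy^idy^j$&$0,2,6,\dots$&$1$\\
mixed&$2,6,\dots$&$\theta^{-1}$\\
pure trace on $\mathbb S^2$&$0,2,6,\dots$&$\theta^{-2}$\\
trace free on $\mathbb S^2$&$\geq4$&$\theta^{-2}$
\end{tabular}
\end{center}
Indeed, $\mathcal A$ is the scalar Laplacian in the first and third rows, the Hodge Laplacian on one--forms in the second, and $\Delta-4$ in the fourth. Combining this with the smoothing property of $2^{\mathcal A}$, we see that for $\theta\leq\frac14$ the norm of $\mathcal R\theta^{-\mathcal A}:L^2(\mathbb S^2)\to C^{11}(\mathbb S^2)$ is at most
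\begin{equation}\label{spectrum}
C\theta^{-2}\ \text{ on }\mathbb Rg_{\mathbb S^2},\qquad C\ \text{ on }(g_{\mathbb S^2})^\perp,\qquad C\theta\ \text{ on }\mathcal T^\perp .
\end{equation}
All three subspaces, and $\mathcal T$, are invariant.

In the next lemma it is essential that $C_0$ does not depend on $\theta$.

\begin{lemma}[evolution of a slab]\label{evolution}
There is $C_0=C_0(n,a)\geq1$ such that the following holds for $\theta\leq\frac14$, $\delta\leq\delta(n,a,\theta)$ and $L\geq L_0(n,a,\theta,\delta)$. Let $g(t)$ be a closed Ricci flow on $I=[-1,-\vartheta]$, where $\vartheta\in[\theta^2/4,\frac12]$. Let $\Phi:Z_{10L}\to M$ be an embedding such that $\Phi^*g(-1)-\bar g$ satisfies s1) and s2).

Then there is a smooth family of embeddings $\Phi_t:Z_{4L}\to M$ with $\Phi_{-1}=\Phi$, such that $\Phi^{-1}\circ\Phi_t$ moves points by at most $1$, the functions $y^i\circ\Phi_t^{-1}$ solve the heat equation, and $h(t)=\Phi_t^*g(t)-\bar g(t)$ has the following properties.
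\begin{enumerate}
\item $L^j\|\partial^jh(t)\|\leq C_\theta\delta$ for $0\leq j\leq k$ and $t\in I$.
\item For each $y\in B_{4L}$ there is $|\zeta|\leq C\delta$ with $\|h(t)(\cdot,y)-h_\zeta(t)\|_{\mathbb S^2}\leq C_\theta L^{-\gamma}$ for all $t\in I$.
\item If $\vartheta=\theta^2$, put $L'=L/\theta$ and $h'=\mathcal Rh(-\theta^2)$, and let $2b(y)g_{\mathbb S^2}$ be the $L^2$ projection of $h'(\cdot,y)$ to $\mathbb Rg_{\mathbb S^2}$. Then on $Z_{4L'}$, for $0\leq j\leq k$,
$$L'^j\|\partial^jb\|\leq C_0\theta^{-2}\delta,\qquad L'^j\|\partial^j(h'-2bg_{\mathbb S^2})\|\leq C_0\delta,\qquad e(h',y)\leq C_0\theta L^{-\gamma}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Write $[\cdot]_{l;\rho}$ for the parabolic $C^{l,1/2}$ norm on $Z_\rho\times I$. We may assume $L^{-\gamma}\leq\delta$.

\emph{Step 1: the gauge.} We claim that $\Phi^*g(t)-\bar g(t)$ tends to $0$ in the parabolic $C^6$ norm on $Z_{9L}\times I$ as $\delta\to0$ and $L\to\infty$. Consider any such sequence, translated in $y$ so that a given point of $B_{9L}$ becomes the origin. Pseudolocality bounds the curvature on larger and larger balls, for a time depending only on $n$ and $\theta$. Shi's estimates with initial derivative bounds \cite[Theorem 3.29]{MT} then bound $\nabla^j\riem$, $j\leq8$, up to the initial time. A subsequence converges locally in $C^6$ to a complete Ricci flow of bounded curvature starting at $\bar g$. By uniqueness \cite{CZ} this flow is $\bar g(t)$. Finitely many repetitions cover $I$ and prove the claim.

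Use a cutoff to define metrics $\hat g(t)$ on $Z$, equal to $\Phi^*g(t)$ on $Z_{8L}$ and to $\bar g(t)$ outside $Z_{9L}$. Consider the harmonic map heat flow $f_t:(Z,\hat g(t))\to(Z,\bar g(t))$ with $f_{-1}=\mathrm{id}$. Written for $f_t=\exp X_t$, it is a semilinear parabolic system for the vector field $X$, solved by $X=0$ when $\hat g(t)=\bar g(t)$. Schauder theory and the implicit function theorem in uniform H\"older spaces give a solution on $I$ with $[X]_{5;\infty}$ as small as we wish. So $f_t$ is a diffeomorphism, and we put $\Phi_t=\Phi\circ f_t^{-1}$ on $Z_{7L}$. The $\mathbb R^m$ components of $f_t$ solve the heat equation.

The tensor $h$ has $[h]_{3;7L}$ small and solves the Ricci--DeTurck equation \cite[Appendix A]{BK}
\begin{equation}\label{deturck}
\partial_th=\Delta_yh+\tfrac1{2|t|}\mathcal Ah+E(h).
\end{equation}
Here $E$ is a smooth function of $(t,h,\bar\nabla h,\bar\nabla^2h)$ that does not depend explicitly on $y$ and vanishes to second order at $h=0$. The principal part of the right side is $(\bar g(t)+h)^{\alpha\beta}\bar\nabla_\alpha\bar\nabla_\beta h$. Local Schauder estimates up to the initial time, together with s1), give $[h]_{10;6L}\leq C_\theta$.

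\emph{Step 2: proof of (1).} Suppose that $w$ solves a linear system with this principal part, with coefficients bounded by $C_\theta$ in $[\cdot]_{8;6L}$, and with source $F$. Multiply $w$ by a cutoff function whose derivatives are $O(L^{-1})$ and apply the Schauder estimate for the Cauchy problem. For $5L\leq\rho\leq6L$ and $\rho'=\rho-L/(k+1)$ we get
\begin{equation}\label{schauder}
[w]_{10;\rho'}\leq C_\theta\big(\|w(-1)\|_{Z_\rho}+[F]_{8;\rho}+L^{-1}[w]_{9;\rho}\big).
\end{equation}
The tensor $h$ solves such a system with $F=0$. Taking $\rho=6L$ gives $[h]_{10;\rho'}\leq C_\theta(\delta+L^{-1})\leq C_\theta\delta$.

Assume that $[\partial^ih]_{10;\rho}\leq C_\theta\delta L^{-i}$ for $i<j$. Then $w=\partial^jh$ solves the linearization of \eqref{deturck} at $h$, with a source made of products of at least two factors $\bar\nabla^l\partial^ih$. Here $l\leq2$, $1\leq i<j$, and the orders $i$ add up to $j$. Thus $[F]_{8;\rho}\leq C_\theta\delta^2L^{-j}$. Also $[w]_{9;\rho}\leq C_\theta\delta L^{1-j}$, by the assumption for $i=j-1$. So \eqref{schauder} continues the induction, and we obtain
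\begin{equation}\label{derivatives}
[\partial^jh]_{10;5L}\leq C_\theta\delta L^{-j},\qquad0\leq j\leq k .
\end{equation}

\emph{Step 3: the first two estimates of (3).} Let $\chi(y)$ be a cutoff function equal to $1$ on $B_{4L}$, supported in $B_{5L}$, with derivatives $O(L^{-1})$. By \eqref{derivatives}, $u=\chi L^j\partial^jh$ solves the linear part of \eqref{deturck} on $Z$ with a source of norm at most $C_\theta(\delta^2+\delta/L)\leq C_\theta\delta^2$. Hence on $Z_{4L'}$
$$L'^j\partial^jh'=\mathcal Ru(-\theta^2)=\mathcal R\,e^{(1-\theta^2)\Delta_y}\theta^{-\mathcal A}u(-1)+O(C_\theta\delta^2)$$
in the norm $\|\cdot\|$. We have $|u(-1)|\leq\delta$, the Euclidean heat operator is smoothing, and the substitution $y\mapsto\theta y$ does not increase H\"older norms. The two estimates follow from \eqref{spectrum} once $C_\theta\delta\leq1$.

\emph{Step 4: distance to the cylinders.} Fix $y\in B_{4L}$ and let $\zeta$ realize $e(h(-1),y)$. Then $\|h_\zeta\|\leq2\delta$, so $|\zeta|\leq C\delta$. The metrics $g_\zeta(t)$ form a Ricci flow, and the identity $(Z,g_\zeta(t))\to(Z,\bar g(t))$ is harmonic, being conformal on $\mathbb S^2$ and linear on $\mathbb R^m$. So $h_\zeta(t)$ solves \eqref{deturck}.

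By \eqref{derivatives}, the terms of \eqref{deturck} containing a $y$--derivative of $h$ are $O(C_\theta\delta/L)$. Therefore $w(t)=h(t)(\cdot,y)-h_\zeta(t)$ satisfies on $\mathbb S^2\times I$
$$\big[\partial_tw-\tfrac1{2|t|}\mathcal Aw\big]_8\leq C_\theta\delta\big([w]_{10}+L^{-1}\big),\qquad\|w(-1)\|\leq L^{-\gamma}.$$
For small $\delta$ the Schauder estimate gives $[w]_{10}\leq C_\theta L^{-\gamma}$, which is (2).

If $\vartheta=\theta^2$, it follows that $w(-\theta^2)=\theta^{-\mathcal A}w(-1)+O(C_\theta\delta L^{-\gamma})$. By \eqref{rescale} and \eqref{spectrum},
$$h'(\cdot,y)=h_{\zeta'}+w_0+O\big((C\theta+C_\theta\delta)L^{-\gamma}\big),$$
where $|\zeta'|\leq C_\theta\delta$, $w_0\in\mathcal T$ and $\|w_0\|\leq C_\theta L^{-\gamma}$. Write $w_0$ as the derivative of $\zeta\mapsto h_\zeta$ at $0$ in a direction $\zeta''$. Then $h_{\zeta'}+w_0=h_{\zeta'+\zeta''}+O(C_\theta\delta L^{-\gamma})$. Taking $C_\theta\delta\leq\theta$ proves the last estimate.
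\end{proof}

\section{The decomposition of slabs and the weighted estimate}

In this section the flow is normalized, and $\mathfrak m$ is the measure $\mathcal D\,r^{-a}\,dV_{g(0)}$ on $M$. We prove the following local form of Theorem \ref{weighted}.

\begin{theorem}\label{local}
There is $\xi=\xi(n,\Lambda,a)>0$ such that $\mathfrak m(B^*(x,\sigma))\leq C(n,\Lambda,a)\,\sigma^{m-a}$ for all $x\in M$ and $\sigma\leq\xi$.
\end{theorem}

We call a slab $Q=(\Phi,t,\sigma,L)$
\begin{itemize}
\item[1)] \emph{short} if $L<L_0$,
\item[2)] \emph{terminal} if $L\geq L_0$ and $T_Q\geq\theta^2\sigma^2/4$,
\item[3)] \emph{divisible} if $L\geq L_0$ and $T_Q<\theta^2\sigma^2/4$.
\end{itemize}
Independently of this, we call $Q$ \emph{critical} if $|T_Q|\leq8C_0\delta\sigma^2$.

If $Q$ is not short, we apply Lemma \ref{evolution} to the flow $s\mapsto\sigma^{-2}g(T_Q+\sigma^2s)$. We take $\vartheta=T_Q/\sigma^2$ if $Q$ is terminal and $\vartheta=\theta^2$ if it is divisible. The time $s=-\vartheta$ corresponds to $t'=T_Q-\vartheta\sigma^2\leq0$. Let $\chi(y)$ be a standard cutoff function equal to $1$ on $B_L$ and supported in $B_{2L}$. Since the coordinates $y^i$ solve the heat equation, $u=\chi\circ\Phi_s^{-1}$ satisfies $|(\partial_s-\Delta)u|\leq CL^{-2}$. For large $L_0$, \eqref{transport} gives
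\begin{equation}\label{mass}
\nu_{x;t'}(\Phi_{-\vartheta}(Z_{2L}))\geq\tfrac13\qquad\text{for all }x\in A(Q).
\end{equation}

\inlinesubsection{Terminal slabs} These reach time $0$ while they are still cylindrical.

\begin{lemma}\label{terminal}
For a suitable $K=K(n)$, every terminal slab satisfies $\mathfrak m(A(Q))\leq C_\theta W(Q)$.
\end{lemma}

\begin{proof}
Here $t'=0$, so \eqref{mass} says that $A(Q)\subset\Phi_{-\vartheta}(Z_{2L})$. This set has $g(0)$--volume at most $C_\theta\sigma^nL^m$.

By Lemma \ref{evolution}(1), for small $\delta$ the flow near this set is, at scale $\sqrt{T_Q}$ and during $[-T_Q,0]$, as close as we wish to the cylinder with extinction time $T_Q$. This gives $\scal\geq1/(2T_Q)$ at time $0$. With pseudolocality for later times it also gives $c(n)T_Q\leq r^2\leq C(n)T_Q$. So the last term of $\mathcal D$ vanishes on $A(Q)$ if $K=2/c(n)$.

By Lemma \ref{evolution}(2), and by (1) with $j=1$, the $3$--jet of the rescaled metric at each point is within $C_\theta L^{-\gamma}$ of that of an exact cylinder $g_\zeta(-\vartheta)$. The curvature of the latter is parallel and lies in $\mathcal C$. Hence $\mathcal Dr^{-a}\leq C_\theta\sigma^{-2-a}L^{-\gamma}$ on $A(Q)$, and the lemma follows.
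\end{proof}

\inlinesubsection{Divisible slabs} The next lemma is the main step of the proof.

\begin{lemma}[decomposition]\label{decomposition}
The constants $\theta,\delta,L_0$ can be chosen so that every divisible slab $Q$ has at most $C_\theta$ children $Q_i=(\Phi_i,t',\sigma_i,L_i)$, which are slabs with the following properties.
\begin{enumerate}
\item $\sigma_i^2\leq2\theta^2\sigma^2$, $\ |T_{Q_i}-T_Q|\leq2C_0\delta\sigma^2$, and $W(Q_i)\leq C_\theta W(Q)$.
\item $A(Q)\subset\bigcup_iA(Q_i)$.
\item $\sum_{Q_i\text{ critical}}W(Q_i)\leq\frac12W(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h',b,L'$ be as in Lemma \ref{evolution}(3), and put $\Phi'=\Phi_{-\theta^2}\circ D_\theta$. Then $(\theta\sigma)^{-2}\Phi'^*g(t')=\bar g+h'$ on $Z_{4L'}$. We take $\theta$ so small that $2C_0\theta^{1-\gamma}\leq1$, which gives
\begin{equation}\label{defect}
e(h',y)\leq\tfrac12L'^{-\gamma}.
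\end{equation}

\emph{Step 1: the covering.} Let $\kappa\leq\frac1{100}$ be a constant depending only on $n$ and $a$, to be chosen before $\theta$. Put $s_*=\kappa\theta^{2/k}L'$, so that
\begin{equation}\label{top}
s_*^k\,\|\partial^kb\|\leq C_0\kappa^k\delta .
\end{equation}
For $y\in B_{2L'}$ let $s(y)$ be the largest $s\leq s_*$ such that the oscillation of $b$ on $B(y,20s)$ is at most $\kappa\delta$. The function $s$ is $\frac1{20}$--Lipschitz, and the gradient bound for $b$ gives
\begin{equation}\label{smallest}
s(y)\geq C^{-1}\kappa\theta^2L' .
\end{equation}
Choose a maximal set of points $y_i\in B_{2L'}$ such that the balls $B(y_i,L_i/100)$ are disjoint, where $L_i=s(y_i)$. By the Lipschitz bound the balls $B(y_i,L_i/4)$ cover $B_{2L'}$. By \eqref{smallest} there are at most $C_\theta$ of them, and $L_i\geq1$ if $L_0$ is large.

\emph{Step 2: the children.} Let $\zeta_i=(\beta_i,v_i,G_i)$ realize $e(h',y_i)$, so that $|\zeta_i|\leq C_\theta\delta$. We claim that on $\mathbb S^2\times B(y_i,15L_i)$
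\begin{equation}\label{child}
L_i^j\,\|\partial^j(h'-h_{\zeta_i})\|\leq C\kappa\delta,\qquad0\leq j\leq k,
\end{equation}
with $C$ independent of $\kappa$. Let $j\geq1$. For the part $h'-2bg_{\mathbb S^2}$, the bound follows from Lemma \ref{evolution}(3) and $L_i\leq\kappa L'$. For $b$, interpolation between the oscillation bound and \eqref{top} gives $L_i^j\sup|\partial^jb|\leq C\kappa\delta$ for $1\leq j\leq k$. Since $L_i\geq1$, these bounds and \eqref{top} also control the higher derivatives that enter $L_i^j\|\partial^jb\|$. The case $j=0$ follows from the case $j=1$ and \eqref{defect}, once $L_0^{-\gamma}\leq\kappa\delta$.

Define
$$\Psi_i(\omega,z)=\big(\psi_{v_i}^{-1}(\omega),\ y_i+\sqrt{1+\beta_i}\,(I+G_i)^{-1/2}z\big),\qquad\Phi_i=\Phi'\circ\Psi_i,\qquad\sigma_i^2=(1+\beta_i)\theta^2\sigma^2 .$$
For small $\delta$ we have $|\beta_i|\leq\frac12$, and
$$\mathbb S^2\times B(y_i,L_i/2)\subset\Psi_i(Z_{L_i}),\qquad\Psi_i(Z_{10L_i})\subset\mathbb S^2\times B(y_i,15L_i).$$
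The operation $(1+\beta_i)^{-1}\Psi_i^*$ sends $g_{\zeta_i}(-1)$ to $\bar g$, sends nearby metrics $g_\zeta(-1)$ to metrics of the same form, and increases norms by at most a factor $2$. Thus \eqref{child} gives s1) if $\kappa$ is small, and \eqref{defect} gives s2) because $L_i\leq L'$. Moreover $t'\leq-\frac34\theta^2\sigma^2\leq-\frac12\sigma_i^2$. So $Q_i$ is a slab.

Since $\psi_v^*g_{\mathbb S^2}$ has area $4\pi$, the projection of $h_{\zeta_i}$ to $\mathbb Rg_{\mathbb S^2}$ is $2\beta_ig_{\mathbb S^2}$. Hence, for large $L_0$,
\begin{equation}\label{times}
|\beta_i-b(y_i)|\leq\delta,\qquad T_{Q_i}=T_Q+\beta_i\theta^2\sigma^2 .
\end{equation}
Together with $|b|\leq C_0\theta^{-2}\delta$ and $L_i\leq L'$, this proves (1).

\emph{Step 3: proof of (2).} Let $x\in A(Q)$, and let $B$ be the $g(t')$--ball of radius $\sqrt{4H|t'|}$ about a centre of $x$ at time $t'$. Then $\nu_{x;t'}(B)\geq\frac34$. By \eqref{mass}, $B$ meets $\Phi'(\mathbb S^2\times B(y_i,L_i/4))$ for some $i$. Its radius is at most $C\sigma$ by Lemma \ref{carry}, whereas $\theta\sigma L_i\geq C_\theta^{-1}L_0\sigma$. So $B\subset\Phi_i(Z_{L_i})$ if $L_0$ is large, and $x\in A(Q_i)$.

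\emph{Step 4: proof of (3).} Put $b_*=-T_Q/(\theta\sigma)^2$. If $Q_i$ is critical, \eqref{times} gives $|b(y_i)-b_*|\leq17C_0\delta$.

Cover $B_{2L'}$ by $C(L'/s_*)^m$ balls $B(y_*,s_*)$ with $y_*\in B_{2L'}$, and fix one of them. Let $P$ be the Taylor polynomial of $b$ at $y_*$ of degree $k-1$. By \eqref{top}, on $B(y_*,21s_*)$ we have
$$|b-P|\leq C\kappa^k\delta\leq\kappa\delta/8$$
if $\kappa$ is small. This is the last condition on $\kappa$, which we now fix.

Consider a critical child with $y_i\in B(y_*,s_*)$ and $L_i<s_*$. The oscillation of $b$ on $B(y_i,20L_i)$ equals $\kappa\delta$. So $P$ is not constant, and on this ball it takes a value $\ell\in\frac{\kappa\delta}2\mathbb Z$ with $|\ell-b_*|\leq19C_0\delta$. There are at most $C$ such values $\ell$. For the children with $s\leq L_i<2s$, the disjoint balls $B(y_i,L_i/100)$ therefore lie within distance $41s$ of one of $C$ level sets of $P$. By \eqref{wongkew} their number is at most $C(s_*/s)^{m-1}$. By \eqref{smallest} only $C\log\theta^{-1}$ dyadic values of $s$ occur. By disjointness, at most $C$ children with $y_i\in B(y_*,s_*)$ have $L_i=s_*$. Summing over $s$ and $y_*$,
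$$\sum_{Q_i\text{ critical}}L_i^{m-1}\leq C\log(\theta^{-1})\,s_*^{m-1}\Big(\frac{L'}{s_*}\Big)^m\leq C\theta^{-2/k}\log(\theta^{-1})\,L'^{m-1}.$$
Since $L_i^{1-\gamma}\leq L'^{1-\gamma}$ and $L'=L/\theta$, we conclude that
$$\sum_{Q_i\text{ critical}}W(Q_i)\leq C\theta^{-2/k}\log(\theta^{-1})\,(\theta\sigma)^{m-a}L'^{m-\gamma}=C\theta^{\gamma-a-2/k}\log(\theta^{-1})\,W(Q).$$
The exponent of $\theta$ is positive. We fix $\theta$ so that the factor in front of $W(Q)$ is at most $\frac12$, and then fix $\delta$ and $L_0$.
\end{proof}

\inlinesubsection{Induction on the entropy} We now combine the decomposition with Lemma \ref{trichotomy}.

\begin{proof}[Proof of Theorem \ref{local}]
Let $\lambda$ be a constant to be chosen, and let $\xi$ be given by Lemma \ref{trichotomy}. For $N\in\mathbb R$ put $M_{N,\sigma}=\{x:\mathcal N_x(\xi^{-1}\sigma^2)\geq N\}$. This set grows as $\sigma$ decreases. For a slab of scale $\sigma$ write $I_N(Q)=\mathfrak m(A(Q)\cap M_{N,\sigma})$, and define
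$$\mathbf B(N)=\sup\frac{\mathfrak m(B^*(x,\sigma)\cap M_{N,\sigma})}{\sigma^{m-a}},\qquad\mathbf S(N)=\sup\frac{I_N(Q)}{W(Q)} .$$
The suprema run over all balls and slabs of scale $\sigma\leq\xi$, and $\mathbf S(N)=0$ if there are no such slabs. Both are finite. Indeed, the flow is smooth on $M\times[-1,0]$, so the density of $\mathfrak m$ is bounded and the scales of slabs are bounded below, and Lemma \ref{bamler}(3) bounds the volume of balls.

We first show that, for some $C_2=C_2(n,a)$,
\begin{equation}\label{SB}
\mathbf S(N)\leq C_2(1+\mathbf B(N)).
\end{equation}
If $Q$ is short or terminal, Lemmas \ref{carry} and \ref{terminal} give
\begin{equation}\label{leaf}
I_N(Q)\leq C(n,a)(1+\mathbf B(N))W(Q).
\end{equation}
Suppose that $Q$ is divisible and not critical. By Lemma \ref{decomposition}(1) its children satisfy $|T_{Q_i}|\geq\frac34|T_Q|$, hence $|T_{Q_i}|/\sigma_i^2\geq2|T_Q|/\sigma^2$. In particular they are not critical. We continue to decompose all divisible descendants. After a number of generations depending only on $n$ and $a$, this ratio exceeds $4n$, and by Lemma \ref{carry} the remaining slabs carry no points. So $A(Q)$ is carried by boundedly many short or terminal slabs, each of weight at most $C(n,a)W(Q)$. Thus \eqref{leaf} holds, with a larger constant, for all slabs that are not critical.

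For an arbitrary divisible slab, Lemma \ref{decomposition} now gives
$$I_N(Q)\leq\big(\tfrac12\mathbf S(N)+C(n,a)(1+\mathbf B(N))\big)W(Q).$$
Taking the supremum and absorbing the first term proves \eqref{SB}.

Next consider $B^*(x,\sigma)\cap M_{N,\sigma}$. Its points outside $\mathcal P_{\sigma,\xi}(x)$ belong to $M_{N+\xi,\xi\sigma}$, and they are covered by $C(n,\xi)$ balls $B^*(\cdot,\xi\sigma)$. To the remaining points we apply Lemma \ref{trichotomy}. In its second case we use \eqref{radius} and Lemma \ref{bamler}(3). In its third case the slab has weight $C_1^{m-\gamma}\lambda^{\gamma-a}\sigma^{m-a}$. Altogether,
$$\mathbf B(N)\leq C_1\lambda^{1-a}\mathbf B(N)+C(n)+C_1^{m-\gamma}\lambda^{\gamma-a}\mathbf S(N)+C(n,\xi)\mathbf B(N+\xi).$$
The constants $C_1$ and $C_2$ do not depend on $\lambda$ or $\xi$. By \eqref{SB} we can choose $\lambda=\lambda(n,\Lambda,a)$ so small that the terms containing $\mathbf B(N)$ are absorbed. Then
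$$\mathbf B(N)\leq C(n,\Lambda,a)\big(1+\mathbf B(N+\xi)\big).$$
Since $\mathbf B(N)=0$ for $N>0$, at most $\Lambda/\xi+1$ iterations bound $\mathbf B(-\Lambda)$. As $M_{-\Lambda,\sigma}=M$, the theorem follows.
\end{proof}

\begin{proof}[Proof of the estimate in Theorem \ref{weighted}]
Normalize the flow. Choose a maximal set of points $x_i$ whose centres at time $-\xi^2$ are at mutual distance at least $2\sqrt{2H}\xi$. By Lemma \ref{bamler}(1) there are at most $C(n,\Lambda,a)\vol_{g(-\xi^2)}(M)$ of them, and every $x\in M$ has $d_\xi(x,x_i)\leq C(n)\xi$ for some $i$. Lemma \ref{bamler}(3) and Theorem \ref{local} give $\mathfrak m(M)\leq C(n,\Lambda,a)\vol_{g(-\xi^2)}(M)$. Scaling back gives the estimate.
\end{proof}

\section{Applications of the weighted estimate}

We return to a flow on $[0,T)$ satisfying \eqref{entropy}. Constants $C$ now depend on $n$, $\Lambda$ and the exponent involved.

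\inlinesubsection{Curvature bounds} We first show that the total scalar curvature is almost nonincreasing.

\begin{lemma}\label{monotone}
For $a\in(0,1)$ and $t_2/2\leq t_1<t_2<T$ we have $\int_Mr^{-2}\,dV_{g(t_2)}\leq C(n,\Lambda)V/t_2$, and
$$\int_M\scal\,dV_{g(t_2)}\leq\int_M\scal\,dV_{g(t_1)}+\frac{CV}{t_2}\Big(1-\frac{t_1}{t_2}\Big)^{a/2}.$$
\end{lemma}

\begin{proof}
Rescale so that $t_2=1$. Write $\tau=1-t\in(0,\frac12]$ and $S=\scal$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
$$\phi(S,t)=S\chi(\tau S),\qquad\eta=\chi\Big(\frac\tau{4Kr^2}\Big),\qquad J(t)=\int_M\phi\,\eta\,dV_{g(t)} .$$
We have $|\phi_S|\leq C$, $|\phi_{SS}|\leq C\tau$ and
$$\phi_t+S^2\phi_S-S\phi=S^2\chi'(\tau S)(\tau S-1)\leq0 .$$
Using $\partial_tS=\Delta S+2|\ric|^2$ and $\partial_tdV=-S\,dV$, and integrating by parts, we get for almost every $t$
$$J'\leq\int_M\Big(\eta\,\phi_S(2|\ric|^2-S^2)-\eta\,\phi_{SS}|\nabla S|^2-\phi_S\langle\nabla S,\nabla\eta\rangle+\phi\,\partial_t\eta\Big)dV .$$
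The integrand is supported in $\{\tau\leq8Kr^2\}$. There each of its four terms is at most $C\mathcal Dr^{-2}$. For the first term, note that $2|\ric|^2-S^2$ is a quadratic form in $\riem$ that vanishes on $\mathcal C$. For the second and third, use $|\nabla S|\leq C\mathcal D/r$, $|\nabla\eta|\leq C/r$ and $\mathcal D\leq Cr^{-2}$. The fourth term is at most $Cr^{-4}$ by \eqref{radius}. Where it is nonzero we have $S\leq2/\tau\leq1/(2Kr^2)$, so $\mathcal D\geq\frac12r^{-2}$.

Theorem \ref{weighted} now gives
$$J'\leq C\tau^{-1+a/2}\int_M\mathcal Dr^{-a}\,dV\leq CV\tau^{-1+a/2}.$$
The flow is smooth at time $1$, so $J=\int_MS\,dV$ for $t$ close to $1$. Hence
$$\int_MS\,dV_{g(1)}\leq J(t_1)+CV(1-t_1)^{a/2}.$$
Take $t_1=a=\frac12$. Since $J(\frac12)\leq4V$ and $r^{-2}\leq KS+\mathcal D\leq KS+\mathcal Dr^{-a}$, the first assertion follows.

For general $t_1$, the first assertion at time $t_1$ shows that $\{\eta<1\}$ has volume at most $CV(1-t_1)$. As $S\geq-n$, we get $J(t_1)\leq\int_MS\,dV_{g(t_1)}+CV(1-t_1)$. This proves the second assertion.
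\end{proof}

\begin{proof}[Proof of the estimates in Theorem \ref{main}]
Estimate \eqref{L1} follows from Lemma \ref{monotone} and \eqref{radius}.

Elements of $\mathcal C$ are nonnegative operators of rank at most one. By Weyl's inequality for eigenvalues, $|\lambda_i|\leq C\mathcal D$ for $i\geq2$. By \eqref{radius}, $\mathcal D^p\leq C\mathcal Dr^{-2(p-1)}$. So \eqref{Lp} follows from Theorem \ref{weighted} with $a=2(p-1)$.

For \eqref{Lq} take $a=3-2/q\in(0,1)$. Then $|\nabla\riem|^q\leq(\mathcal D/r)^q=(\mathcal Dr^{-a})^q(r^{-2})^{1-q}$, and H\"older's inequality gives
$$\int_M|\nabla\riem|^q\,dV_{g(t)}\leq(CVt^{-1-a/2})^q(CVt^{-1})^{1-q}=CVt^{-3q/2}.\qedhere$$
\end{proof}

\inlinesubsection{Convergence at the singular time} The almost monotonicity gives convergence of the total scalar curvature, and the weighted estimate controls the rest of the tensor.

\begin{proof}[Proof of Theorem \ref{limit}]
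In Lemma \ref{monotone} let first $t_2\to T$ and then $t_1\to T$. This shows that the upper limit of the bounded function $\int_M\scal\,dV_{g(t)}$ is at most its lower limit, so the function converges.

By \eqref{radius}, $r(\cdot,t)$ converges uniformly to a continuous function $r(\cdot,T)$, and $\Omega=\{r(\cdot,T)>0\}$. The metrics converge smoothly on each compact set $\Omega_s=\{r(\cdot,T)\geq s\}$, $s>0$. By Fatou's lemma, $|\riem|$ is integrable on $(\Omega,g(T))$. For $t$ close to $T$ we have $r(\cdot,t)<2s$ outside $\Omega_s$. Lemma \ref{monotone} and Theorem \ref{weighted} then give
\begin{equation}\label{tail}
\vol_{g(t)}(M\setminus\Omega_s)\leq C's^2,\qquad\int_{M\setminus\Omega_s}\mathcal D\,dV_{g(t)}\leq C's^{1/2},
\end{equation}
with $C'$ independent of $s$ and $t$. Define
$$\Theta=\lim_{t\to T}\int_M\scal\,dV_{g(t)}-\int_\Omega\scal\,dV_{g(T)} .$$
The first bound in \eqref{tail} and the lower bound on $\scal$ show that $\Theta\geq0$.

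The function $F_0=F-F(\riem_{\rm cyl})\scal$ is Lipschitz and vanishes on $\mathcal C$, so $|F_0(\riem)|$ is bounded by a multiple of $\mathcal D$. Letting $t\to T$ and then $s\to0$, the second bound in \eqref{tail} gives
$$\int_MF_0(\riem)\,dV_{g(t)}\to\int_\Omega F_0(\riem)\,dV_{g(T)} .$$
This proves the identity. The statement on the volume follows from $\frac d{dt}\vol_{g(t)}(M)=-\int_M\scal\,dV_{g(t)}$.
\end{proof}

\inlinesubsection{Sharpness of the exponents} It remains to prove the last assertions of Theorems \ref{main} and \ref{weighted}. On the shrinking product $\mathbb S^3\times T^{n-3}$, the integral of $\lambda_2^p$ is a positive multiple of $(T-t)^{3/2-p}$. So \eqref{Lp} fails for $p>\frac32$.

For \eqref{Lq} we use the neckpinch of Angenent--Knopf \cite{AK}. It is an $SO(3)$--invariant type--I flow on $\mathbb S^3$ that becomes singular while the curvature stays bounded near the two poles. By Perelman's canonical neighbourhood theorem \cite[Theorem 12.1]{P} there are $\ell_0,c>0$ with the following property. If $\scal(x,t)=\ell\geq\ell_0$, then on $B_{g(t)}(x,c\ell^{-1/2})$ we have $\scal\geq\ell/2$ and $|\riem|\leq\ell/c$, and the injectivity radius is at least $c\ell^{-1/2}$. If $\ell_0$ is large, this ball contains no pole.

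If the orbit of $x$ had diameter much smaller than $\ell^{-1/2}$, its centre of mass would be a fixed point in this ball. So the orbit, a round sphere, has area at least $c'/\ell$. Every value $\ell\in[\ell_0,\max_M\scal]$ is attained, and the coarea formula gives
$$\int_M|\nabla\scal|\,dV_{g(t)}\geq c'\log\frac{\max_M\scal(\cdot,t)}{\ell_0}\longrightarrow+\infty\qquad\text{as }t\to T .$$
The product with a flat $T^{n-3}$ shows that \eqref{Lq} fails for $q=1$ in every dimension. Since $|\nabla\riem|\leq\mathcal Dr^{-1}$, Theorem \ref{weighted} fails for $a=1$ as well.

\end{document}
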